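\documentclass[11pt]{article}
\usepackage[total={7in, 8in}]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bx}{\bar x}
\newcommand{\bs}{\bar\sigma}
\newcommand{\lea}{\lessapprox}

\title{The Rate of Growth in $\ell^p$ of Convolution Powers of Complex Functions\\ \textit{The two-dimensional case}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the rate at which the convolution powers of an arbitrary finitely supported complex function $\phi$ on $\Z^2$ grow as operators on $\ell^p$, for every $1\le p\le\infty$. If $\sup|\widehat\phi|=1$, the norm of the $n$th power lies between $cn^{\gamma(p)}$ and $C_\epsilon n^{\gamma(p)+\epsilon}$. Here $\gamma$ is a piecewise linear function of $1/p$ with rational coefficients, computed from finitely many Newton polygons. No homogeneity, dissipativity or nondegeneracy is assumed, and $|\widehat\phi|$ may attain its maximum along curves. This gives the exact order of instability of every scalar, one-step, constant-coefficient difference scheme in the plane, and extends one-dimensional theorems of G. W. Hedstrom, P. Brenner and V. Thom\'ee. In one dimension $\gamma$ is always proportional to $|1/2-1/p|$. In the plane two further mechanisms appear, tied to the Bochner--Riesz exponent $4$ and the decoupling exponent $6$, and we show that there are no others.
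\end{abstract}

\section{Introduction and Main Results}

In this article, we compute the growth exponent in $\ell^p$ of the convolution powers of a complex function on $\Z^2$, assuming only that its Fourier transform is analytic.

For $\phi\in\ell^1(\Z^d)$, let $\phi^{(n)}$ be the $n$-fold convolution of $\phi$ with itself and let $\widehat\phi(\xi)=\sum_x\phi(x)e^{ix\cdot\xi}$. As in \cite{ARV26}, we write $\phi\in\mathcal H_d^*$ if $\widehat\phi$ is real-analytic and $\sup|\widehat\phi|=1$, and we put $\Omega(\phi)=\{\xi\in\mathbb T^d:|\widehat\phi(\xi)|=1\}$. Every non-zero finitely supported function is a multiple of an element of $\mathcal H_d^*$. We study
\[
\|\phi^{(n)}\|_{p\to p}=\sup\big\{\|\phi^{(n)}*f\|_p:\|f\|_p\le1\big\},
\]
the largest factor by which $n$ steps of the difference scheme $f\mapsto\phi*f$ can amplify an error. It equals $1$ for $p=2$ and $\|\phi^{(n)}\|_1$ for $p=1,\infty$. The scheme is \emph{stable} in $\ell^p$ if this factor is bounded in $n$. Throughout,
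\[
\theta=\left|\frac12-\frac1p\right|.
\]
Near $\xi_0\in\Omega(\phi)$ we write
\begin{equation}\label{eq:Gamma}
\Gamma(\xi)=\Log\left(\frac{\widehat\phi(\xi_0+\xi)}{\widehat\phi(\xi_0)}\right)=-R(\xi)+iS(\xi),
\end{equation}
with $R\ge0$ and $S$ real. The function $R$ describes dissipation and $S$ describes dispersion.

In one dimension the picture has been complete for more than fifty years. Thom\'ee \cite{Tho65} characterized stability in the maximum norm. Hedstrom \cite{He66} found the growth rate for $p=1,\infty$, and Brenner and Thom\'ee \cite{BT70} found it for all $p$ (see also \cite{BTW75}). If $S$ minus its linear part vanishes to order $r$, and $R$ vanishes to order $s$ with $r<s\le\infty$, then $\xi_0$ contributes the growth
\begin{equation}\label{eq:BT}
n^{\theta(1-r/s)}.
\end{equation}
For the Lax--Wendroff scheme this is the familiar $n^{1/8}$ in the maximum norm.

In several dimensions the published results concern special forms of $\Gamma$. Fedoryuk \cite{Fe67} and Randles and Saloff-Coste \cite{RSC17} gave sufficient conditions for stability. Alves, Randles and Valdovinos \cite{ARV26}, building on work of Coulombel and Faye \cite{CF22}, proved generalized Gaussian estimates when every point of $\Omega(\phi)$ is of positive-homogeneous type. That hypothesis forces stability, so it excludes even the Lax--Wendroff scheme. Early results on $\|\phi^{(n)}\|_1$ in several variables are in \cite{He67,Hei76}. Sharp $L^p$ bounds are known for some purely oscillatory multipliers, such as those of the wave equation \cite{Mi80,Pe80} and those with a phase homogeneous of degree zero \cite{BK23,Sto22}. We know of no published formula for general $\phi$ on $\Z^2$.

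The main difficulty is that the set on which $|\widehat\phi|^n$ is not small can be a thin \emph{curved} strip, even if $\Omega(\phi)$ is a single point. Then $\widehat\phi^{\,n}$ is a multiplier of Bochner--Riesz type twisted by an arbitrary phase, and interpolation between $p=2$ and $p=\infty$ is no longer sharp.

\subsection{Branches and Strips}

\begin{definition}
A \textbf{branch} of $\phi\in\mathcal H_2^*$ consists of a point $\xi_0\in\Omega(\phi)$, orthonormal coordinates $(x,y)$ centered at $\xi_0$, and a real convergent Puiseux series $\psi(x)=o(x)$, defined for small $x>0$. It is a \textbf{ray} if $\psi=0$. It is a \textbf{root branch} if $R\not\equiv0$ and $\psi$ is the real part of a Puiseux root $y(x)$ of $R(x,y)=0$.
\end{definition}

Fix a branch. Put $\sigma=y-\psi(x)$, $t(x)=(1,\psi'(x))$ and $e_2=(0,1)$. The entries of the Hessian of $S$ in the frame $(t,e_2)$ are
\[
a=S_{xx}+2\psi'S_{xy}+(\psi')^2S_{yy},\qquad b=S_{xy}+\psi'S_{yy},\qquad c=S_{yy}.
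\]
We regard $R,a,b,c$ and $\psi''$ as functions of $(x,\sigma)$. Each is a convergent series $g=\sum g_{\mu\nu}x^\mu\sigma^\nu$, where $\nu\in\{0,1,2,\dots\}$ and the $\mu$ are rational, bounded below, and have a common denominator. For $0<\delta\le X\le1$, the \textbf{size} of $g$ on the \textbf{strip}
\[
\Sigma(X,\delta)=\{(x,y):X/2\le x\le 2X,\ |y-\psi(x)|\le\delta\}
\]
is
\[
[g]=[g]_{X,\delta}=\max\{X^\mu\delta^\nu:g_{\mu\nu}\ne0\},\qquad [0]=0.
\]
It depends only on the Newton polygon of $g$. To the strip and to $n$ we attach the numbers
\begin{equation}\label{eq:Parameters}
\begin{gathered}
\ell=\min\big\{X,(\delta/[\psi''])^{1/2}\big\},\qquad k=X/\ell,\qquad H=\max\big\{1,\ n\ell^2[a],\ n\ell\delta[b],\ n\delta^2[c]\big\},\\
D=\max\big\{H,\ (n\ell\delta)^2[ac-b^2]\big\},\qquad E=\max\big\{1,\ nX\delta[b]\big\}.
\end{gathered}
\end{equation}
They satisfy $H\le D\le H^2$ and $E\le kH$.

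These numbers have a simple meaning. The strip is a union of about $k$ \emph{plates}, each comparable to an $\ell\times\delta$ parallelogram. The multiplier $e^{inS}$ spreads the wave packet of one plate over an area $D$ times larger. It also pulls packets from opposite ends of the strip apart, by $E$ times their length $1/\delta$.

We need the thickest strips on which dissipation is weak. Take $n>1$, $X=n^{-u}$ and $\delta=n^{-v}$. We call $u\ge0$ \textbf{admissible} if $n[R]\le1$ for some $v\ge u$, and we let $v(u)$ be the least such $v$. For $v=v(u)$, define $\mathsf k(u)$, $\mathsf d(u)$ and $\mathsf e(u)$ by
\begin{equation}\label{eq:Exponents}
k=n^{\mathsf k(u)},\qquad D=n^{\mathsf d(u)},\qquad E=n^{\mathsf e(u)}.
\end{equation}
None of this depends on $n$. The admissible $u$ form a closed half-line with rational endpoint. On it, $\mathsf k,\mathsf d,\mathsf e$ are continuous, non-negative and piecewise affine, with finitely many pieces and rational coefficients. They vanish for $u\ge1/2$ because $R=O(|\xi|^2)$.

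\subsection{Main Results}

\begin{theorem}\label{thm:Main}
Let $\phi\in\mathcal H_2^*$ and $1\le p\le\infty$. Set
\begin{equation}\label{eq:Formula}
\gamma(p)=\sup\ \max\Big\{\ \theta\,\mathsf d(u)+(4\theta-1)_+\,\mathsf k(u),\ \ \theta\,\mathsf e(u)\ \Big\},
\end{equation}
where the supremum is over all branches of $\phi$ and all admissible $u$. Then there are a constant $C$ and, for each $\epsilon>0$, a constant $C_\epsilon$ such that
\[
C^{-1}n^{\gamma(p)}\le\|\phi^{(n)}\|_{p\to p}\le C_\epsilon\, n^{\gamma(p)+\epsilon}\qquad\text{for all }n\ge1.
\]
The supremum is attained on a finite set of rays and root branches and a finite set of rational values of $u$, both independent of $p$.
\end{theorem}

The term $\theta\mathsf d$ is dispersion, and it is the analogue of \eqref{eq:BT}. The term $(4\theta-1)_+\mathsf k$ comes from the focusing of waves whose frequencies lie along a curve. When $S=0$ it is the exponent of Carleson and Sj\"olin \cite{CS72}. The term $\theta\mathsf e$ comes from packets that start in the same place and end in different places, although none of them need disperse. It can dominate only for $6/5<p<6$, which matches the range of $\ell^2$ decoupling for the parabola \cite{BD15}. The examples below show that none of the three terms can be omitted.

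\begin{corollary}\label{cor:Shape}
Let $\phi\in\mathcal H_2^*$.
\begin{enumerate}[(a)]
\item The limit $\gamma(p)=\lim_n\log\|\phi^{(n)}\|_{p\to p}/\log n$ exists. It is a convex, piecewise linear function of $1/p$ with finitely many pieces and rational coefficients.
\item For $4/3\le p\le4$, we have $\gamma(p)=4\theta\gamma(4)$.
\item The set $\{p:\gamma(p)=0\}$ is $\{2\}$, $[4/3,4]$ or $[1,\infty]$.
\item For $p\le6/5$ and $p\ge6$, the term $\theta\mathsf e$ can be dropped from \eqref{eq:Formula}.
\end{enumerate}
\end{corollary}
\begin{proof}
Items (a) and (b) are immediate. If $\gamma(p)=0$ for one $p\ne2$, then $\mathsf d=\mathsf e=0$ on every branch. Hence $\gamma=(4\theta-1)_+\max\mathsf k$, which gives (c). For (d), use $\mathsf e\le\mathsf k+\mathsf d$ and the inequality $\theta\le4\theta-1$, valid for $\theta\ge1/3$.
\end{proof}

\begin{remark}
The theorem determines the exponent, but not logarithmic corrections. The factor $n^\epsilon$ cannot in general be replaced by a constant; see Subsection \ref{ssec:BR}. We do not treat $d\ge3$, where the question includes the Bochner--Riesz problem for analytic hypersurfaces with curvatures of arbitrary sign.
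\end{remark}

Several tools in the proof are borrowed. Decomposition along Puiseux roots follows Phong and Stein \cite{PS97}. The $L^4$ argument goes back to Fefferman \cite{F73} and C\'ordoba \cite{Co77}, and the boxes $U_\tau$ below are the wave envelopes of Guth, Wang and Zhang \cite{GWZ20}. Our level set estimate uses the broad--narrow method of Bourgain and Guth \cite{BG11} and one step of the high--low method of \cite{GMW20,FGM21}. It is modeled on the amplitude-dependent estimate of Guth and Maldague \cite{GM22}, and we prove the form that we need. The new ingredients are the formula \eqref{eq:Formula}, the count of envelopes occupied by the kernel for an arbitrary analytic phase (Lemmas \ref{lem:Dichotomy} and \ref{lem:Envelopes}), and the matching lower bounds.

\subsection{Example of the Lax--Wendroff Scheme on $\Z^2$}

Write $s_j=\sin\xi_j$, $c_j=1-\cos\xi_j$ and $Q=c_1+c_2+s_1s_2=\frac12\big((s_1+s_2)^2+c_1^2+c_2^2\big)$. The nine-point Lax--Wendroff scheme with both Courant numbers equal to $\lambda>0$ has symbol $\widehat\phi=1-i\lambda(s_1+s_2)-\lambda^2Q$. A computation gives
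\[
\frac{1-|\widehat\phi|^2}{\lambda^2}=\Big(\frac18-\lambda^2\Big)Q^2+\frac{(c_1-c_2)^2}{2}+\frac{\big((s_1-s_2)^2+c_1^2+c_2^2\big)(2c_1+2c_2+Q)}{16}.
\]
So for $\lambda^2\le1/8$ we have $\phi\in\mathcal H_2^*$ and $\Omega(\phi)=\{0\}$. Put $\xi=(x+y,x-y)$; these coordinates are orthonormal up to a harmless factor. Then
\[
S=-2\lambda x+\frac\lambda3\big((1-4\lambda^2)x^3+3xy^2\big)+O(|\xi|^5),
\]
whose Hessian determinant is $4\lambda^2((1-4\lambda^2)x^2-y^2)+O(|\xi|^4)$.

If $\lambda^2<1/8$, then $R\asymp|\xi|^4$. Every branch has $u\ge1/4$, $v(u)=u$ and $\mathsf k=0$. The largest value of $\mathsf d$ is $2-6u=1/2$, at $u=1/4$.

If $\lambda^2=1/8$, then $R\asymp x^6+x^2y^2+y^4$, and only the branches tangent to the $x$-axis change. Since $R$ is even in $y$, its four small roots are purely imaginary, so we may take $\psi=0$. Now $u\ge1/6$ is admissible. For $1/6\le u\le1/4$ we find $v(u)=1/2-u$ and $\mathsf d(u)=1-2u$. Theorem \ref{thm:Main} therefore gives
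\[
\gamma(p)=\frac\theta2\quad\text{if }\lambda^2<\frac18,\qquad\qquad\gamma(p)=\frac{2\theta}3\quad\text{if }\lambda^2=\frac18.
\]
In the maximum norm, the exponent jumps from $1/4$ to $1/3$ at the limit of $\ell^2$ stability.

\subsection{Article Structure}

Section \ref{sec:Main} deduces Theorem \ref{thm:Main} from three lemmas about a single strip. Section \ref{sec:Technical} collects estimates for series and oscillatory integrals, and Section \ref{sec:Key} proves the three lemmas. Section \ref{sec:Examples} gives two examples in which the one-dimensional law fails.

\section{Proof of Theorem \ref{thm:Main}}\label{sec:Main}

Constants implied by $\lesssim$ and $\asymp$ may depend on $\phi$, $p$ and the branch, but not on $n$, $X$ or $\delta$. We write $A\lea B$ if $A\lesssim n^\epsilon B$ for every $\epsilon>0$. A quantity is \emph{negligible} if it is $O(n^{-N})$ for every $N$. Since $1\le\|\phi^{(n)}\|_{p\to p}<\infty$, we may always take $n$ large.

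Let $\|\cdot\|_{M_p}$ be the Fourier multiplier norm on $L^p(\R^2)$. It is unchanged by affine changes of variable and by passage to the dual exponent. A convolution kernel supported on $\Z^2$ acts separately on each coset of $\Z^2$ in $\R^2$, so $\|\phi^{(n)}\|_{p\to p}=\|\widehat\phi^{\,n}\|_{M_p}$. If $m$ is supported in a unit disc, its $2\pi$-periodic extension has norm $\lesssim\|m\|_{M_p}$ \cite{Jo70}.

On a strip we use the normalized coordinates $\bx=x/X$ and $\bs=\sigma/\delta$. An \emph{amplitude} is a function $\omega$ supported in $\Sigma(X,\delta)$, with $|\omega|\lesssim1$, each of whose derivatives in $(\bx,\bs)$ is $\lea1$. In the next two lemmas we assume $\delta\gtrsim1/n$. All three lemmas are proved in Section \ref{sec:Key}.

\begin{lemma}\label{lem:Straight}
For each ray there is $\eta_0>0$ such that, if $X\le\eta_0$, $\delta\le\eta_0X$ and $\omega$ is an amplitude, then $\|\omega e^{inS}\|_{M_p}\lea D^\theta$.
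\end{lemma}

\begin{lemma}\label{lem:Curved}
For each branch with $\psi\ne0$ there is $k_0$ such that, if $X\le1/k_0$, $k\ge k_0$ and $\omega$ is an amplitude, then $\|\omega e^{inS}\|_{M_p}\lea k^{(4\theta-1)_+}D^\theta+E^\theta$.
\end{lemma}

\begin{lemma}\label{lem:Lower}
For each branch and each admissible $u$, $\|\phi^{(n)}\|_{p\to p}\gtrsim n^{\theta\mathsf d(u)+(4\theta-1)_+\mathsf k(u)}+n^{\theta\mathsf e(u)}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
We construct a finite set $\mathfrak B$ of rays and root branches, independent of $p$, such that
\begin{equation}\label{eq:UpperGoal}
\|\phi^{(n)}\|_{p\to p}\lea n^{\gamma_{\mathfrak B}(p)},
\end{equation}
where $\gamma_{\mathfrak B}$ is the supremum \eqref{eq:Formula} restricted to $\mathfrak B$. For each branch, the supremum over $u$ is attained at one of the finitely many rational endpoints of the intervals on which $\mathsf k,\mathsf d,\mathsf e$ are affine. Lemma \ref{lem:Lower} and \eqref{eq:UpperGoal} then show that $\gamma=\gamma_{\mathfrak B}$, and the theorem follows.

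\smallskip\noindent\emph{Step 1: Sectors.} Fix $\xi_0\in\Omega(\phi)$ and a direction, which we take as the positive $x$-axis. If $R\not\equiv0$, the theorems of Weierstrass and Puiseux give
\[
R(x,y)=W(x,y)\,x^{m}\prod_j\big(y-y_j(x)\big),\qquad W(0,0)\ne0.
\]
Let $\psi_0=0$, and let $\psi_1,\psi_2,\dots$ be those real parts $\Re y_j$ that are $o(x)$. If $R\equiv0$, take only $\psi_0$. Choose $0<\eta<\min\{\eta_0/2,1/4\}$ so that the remaining roots satisfy $|\Re y_j(x)|\ge2\eta x$ for small $x$.

Finitely many of the sectors $\{|y|<\eta x\}$ cover a punctured neighborhood of $\xi_0$. We take this neighborhood small enough for all the branches involved. Finitely many such neighborhoods cover $\Omega(\phi)$, and we let $\mathfrak B$ consist of all the corresponding branches $\psi_i$.

Take a smooth partition of unity subordinate to this cover and to the complement of $\Omega(\phi)$. The part of $\widehat\phi^{\,n}$ away from $\Omega(\phi)$ is exponentially small together with its derivatives. A smooth cutoff of $e^{n\Gamma}$ to $|\xi|\lesssim n^{-1/2}$ has norm $O(1)$: after removing a linear phase and rescaling, it has bounded derivatives. We split the rest into sectors, and then dyadically in $x$. It remains to bound $O(\log n)$ multipliers $\chi_Xe^{n\Gamma}$ with $n^{-1/2}\lesssim X\ll1$. Here $\chi_X$ is supported where $X/2\le x\le2X$ and $|y|\le\eta x$, and it has bounded derivatives in $(x/X,y/X)$.

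\smallskip\noindent\emph{Step 2: Strips.} Put $n'=n/(\log n)^2$ and write $X=(n')^{-u}$, so that $0<u<1$. For each $i$ such that $u$ is admissible for $\psi_i$, let
\[
\delta_i=(n')^{-v_i(u)},\qquad\chi_i=\chi\big((y-\psi_i(x))/\delta_i\big).
\]
Here $\chi$ is smooth, supported in $[-1,1]$, and equal to $1$ on $[-1/2,1/2]$. Note that $v_i(u)\le1$. We claim that
\begin{equation}\label{eq:Outside}
R\gtrsim1/n'\quad\text{on the support of }\chi_X\prod_i(1-\chi_i).
\end{equation}
If $R\equiv0$, this support is empty. Otherwise take a point $(x,y)$ in it. Among all the $\psi_i(x)$, admissible or not, choose the one nearest to $y$, at distance $\rho$. Then $\rho\le|y|\le\eta x$, and so $\rho\le|y-y_j(x)|$ for every root. For complex $|\sigma|\le\rho$ it follows that $|\psi_i(x)+\sigma-y_j(x)|\le3|y-y_j(x)|$, and hence $|R(x,\psi_i(x)+\sigma)|\lesssim R(x,y)$. Lemma \ref{lem:Size}(c) gives $[R]_{X,\rho}\lesssim R(x,y)$ for the branch $\psi_i$.

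If $u$ is not admissible for $\psi_i$, then $[R]_{X,\rho}>1/n'$. If it is admissible, then $\delta_i\le2\rho<X$, so $v_i(u)>u$. By minimality $[R]_{X,\delta_i}=1/n'$, and again $[R]_{X,\rho}\gtrsim1/n'$. This proves \eqref{eq:Outside}. The corresponding part of $\chi_Xe^{n\Gamma}$ and each of its derivatives are therefore negligible, and so is its multiplier norm.

Order the strips by decreasing thickness, and write $j\prec i$ if $j$ comes before $i$. The rest of $\chi_Xe^{n\Gamma}$ is $\sum_i\omega_ie^{inS}$, where
\[
\omega_i=\chi_X\,\chi_i\,e^{-nR}\prod_{j\prec i}(1-\chi_j).
\]
Each $\omega_i$ is an amplitude for the strip $\Sigma(X,\delta_i)$ about $\psi_i$. Indeed, $R\ge0$, and the normalized derivatives of $nR$ are $O((\log n)^2)$ by Lemma \ref{lem:Size}(a). For $j\prec i$, the argument of $\chi_j$ is $(\psi_i-\psi_j)/\delta_j+(\delta_i/\delta_j)\bs$. If $[\psi_i-\psi_j]\lesssim\delta_j$, this has bounded derivatives. Otherwise $\chi_j$ vanishes on the strip.

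\smallskip\noindent\emph{Step 3: Estimates.} Suppose that the $i$th strip has $\psi_i\ne0$ and $k\ge k_0$. Replacing $n'$ by $n$ in \eqref{eq:Parameters} changes $D$ and $E$ only by powers of $\log n$. So Lemma \ref{lem:Curved} gives $\|\omega_ie^{inS}\|_{M_p}\lea n^{\gamma_{\mathfrak B}(p)}$.

Otherwise $[\psi_i]=X^2[\psi_i'']\lesssim\delta_i$. Then $\omega_i$ is an amplitude for a strip about the ray, of thickness $\delta=\min\{C\delta_i,2\eta X\}$. By Lemma \ref{lem:Size}(a) for $\psi_i$ and Lemma \ref{lem:Size}(c) for the ray, the size of $R$ on this strip is $\lesssim1/n'$. Choose $n''\asymp n'$ with $n''[R]_{X,\delta}\le1$, and write $X=(n'')^{-u'}$. Then $u'$ is admissible for the ray and $\delta\le(n'')^{-v(u')}$. On a ray, $D$ is a nondecreasing function of $\delta$, so $D\lea n^{\mathsf d(u')}$. Lemma \ref{lem:Straight} now completes the proof of \eqref{eq:UpperGoal}.
\end{proof}

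\section{Preliminary Technical Estimates}\label{sec:Technical}

We begin by comparing sizes with values. The support of a series $g$ has finitely many minimal elements $(\mu,\nu)$ for the product order. We call the corresponding monomials \emph{minimal}.

\begin{lemma}\label{lem:Size}
Let $g$ be a non-zero series and put $\bar g(\bx,\bs)=g(X\bx,\delta\bs)/[g]$.
\begin{enumerate}[(a)]
\item On each compact subset of $\{\Re\bx>0\}\times\mathbb C$, the function $\bar g$ is holomorphic and has bounded derivatives of each order $\ge0$, uniformly for small $X$. If $g$ depends only on $x$, then $|\bar g|\asymp1$.
\item Any sequence with $X\to0$ has a subsequence along which $\bar g$ converges locally uniformly to a non-zero linear combination of the minimal monomials.
\item For $x\asymp X$ small and $0\le\rho\le X$, we have $[g]_{X,\rho}\lesssim\sup\{|g(x,\sigma)|:\sigma\in\mathbb C,\ |\sigma|\le\rho\}$.
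\end{enumerate}
\end{lemma}
\begin{proof}
Write $g=\sum_jx^{\mu_j}\sigma^{\nu_j}g_j$. The sum is over the minimal monomials, and the $g_j$ are convergent series with non-negative exponents and $g_j(0,0)\ne0$. Since $[g]=\max_jX^{\mu_j}\delta^{\nu_j}$, (a) and (b) follow. The coefficient of $\sigma^{\nu_j}$ in $g$ has modulus $\asymp X^{\mu_j}$, so (c) is Cauchy's inequality.
\end{proof}

In the variables $(x,\sigma)$, the derivative $\partial_x$ is differentiation along $t(x)$. From the definitions of $a,b,c$ we obtain
\begin{equation}\label{eq:Codazzi}
a_\sigma=b_x-\psi''c,\qquad b_\sigma=c_x.
\end{equation}
The next lemma says that when the Hessian determinant is abnormally small, the Hessian itself cannot vanish. This spares us from cutting strips along further curves, which would introduce Bochner--Riesz losses that $\widehat\phi^{\,n}$ does not have.

\begin{lemma}\label{lem:Dichotomy}
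Fix a branch and $\Lambda\ge1$. There is $C_0$ such that the following hold whenever $X\le1/C_0$ and $H^2\ge C_0D$.
\begin{enumerate}[(a)]
\item If $k\ge C_0$, then $n\ell^2|a|\ge H/C_0$ for $1/4\le\bx\le4$ and $-\Lambda\le\bs\le\Lambda$.
\item If $\psi=0$ and $\delta\le X/C_0$, then $nX^2|a|+n\delta^2|c|\ge H/C_0$ for $1/4\le\bx\le4$ and $1/4\le\pm\bs\le4$.
\end{enumerate}
\end{lemma}
\begin{proof}
If either statement is false, it fails along a sequence with $X\to0$ and $D/H^2\to0$. In particular $H\to\infty$.

(a) Here also $k\to\infty$. Along a subsequence, $n\ell^2a/H$, $n\ell\delta b/H$ and $n\delta^2c/H$ converge to functions $a_0,b_0,c_0$, not all zero, with $a_0c_0=b_0^2$. The function $\ell^2\psi''/\delta$ converges to a non-zero monomial $w(\bx)$. Multiplying the identities \eqref{eq:Codazzi} by $n\ell^2\delta/H$ and $n\ell\delta^2/H$ and using $\ell/X\to0$, we get
\[
\partial_{\bs}a_0=-wc_0,\qquad\partial_{\bs}b_0=0.
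\]
By Lemma \ref{lem:Size}(b), a non-zero limit that is independent of $\bs$ is a monomial in $\bx$, and so it has no zeros. If $b_0\not\equiv0$, then $a_0c_0=b_0^2$ has no zeros. If $b_0\equiv0$, then $a_0c_0\equiv0$, and the first identity forces $c_0\equiv0$. In that case $a_0$ is non-zero and independent of $\bs$. Either way $a_0$ has no zeros, a contradiction.

(b) Here also $\delta/X\to0$. Let $S^\circ$ be $S$ minus its linear part, so that $H=n[S^\circ]$. Along a subsequence, $nS^\circ/H$ converges to a non-zero polynomial $S_0(\bx,\bs)$ with no affine part and with vanishing Hessian determinant. No monomial of $S_0$ divides another. No two have the same degree, because $\delta/X\to0$.

A $C^2$ function on all of $\R^2$ with vanishing Hessian determinant is an affine function plus a function of one linear form \cite{HN59}. So each homogeneous part of $S_0$ is a multiple of a power of one linear form. It follows that $S_0$ is a multiple of $\bx^j$ or of $\bs^j$, with $j\ge2$. This is again a contradiction.
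\end{proof}

\begin{lemma}\label{lem:Phase}
Let $Q$ and $Q^+$ be fixed compact rectangles with $Q\subset\operatorname{Int}Q^+$. Let $1\le H\le D\le H^2\le n^{O(1)}$ and $M=D/H$. Suppose that $\Psi$ is real on $Q^+$ and holomorphic on a fixed complex neighborhood of $Q^+$, where $\|\Psi''\|\lesssim H$ and $|\det\Psi''|\lesssim D$. Let $\omega$ be supported in $Q$ with all derivatives $\lea1$, and put
\[
K(z)=\int\omega(\zeta)e^{i(\Psi(\zeta)-z\cdot\zeta)}\,d\zeta.
\]
\begin{enumerate}[(a)]
\item Assume that $H^2\lesssim D$, or that $\|\Psi''\|\gtrsim H$ on $Q^+$. Then $\|K\|_1\lea D^{1/2}$. For each $\epsilon>0$, the integral of $|K|$ outside the $n^\epsilon M$-neighborhood of $\nabla\Psi(Q^+)$ is negligible.
\item Assume that $\omega$ has bounded derivatives, and that $\|\Psi''\|\gtrsim H$ and $H+|\det\Psi''|\gtrsim D$ on $Q^+$. Then $\|K\|_\infty\lesssim D^{-1/2}$.
\end{enumerate}
\end{lemma}
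\begin{proof}
All derivatives of $\Psi$ of order at least two are $O(H)$. If $z$ is at distance $\rho\ge H$ from $\nabla\Psi(Q^+)$, integration by parts gives $|K(z)|\lea\rho^{-N}$ for every $N$. Suppose first that $H\le n^\epsilon M$, which includes the case $H^2\lesssim D$. Then $K$ has negligible mass outside the stated neighborhood, whose area is $O(n^{2\epsilon}M^2)=O(n^{2\epsilon}D)$. The Cauchy--Schwarz inequality and Plancherel's theorem give $\|K\|_1\lea n^\epsilon D^{1/2}$.

Now suppose that $\|\Psi''\|\gtrsim H$ on $Q^+$. In (a) we may assume $H\ge n^\epsilon$. After a finite partition of unity and a rigid motion, $|\Psi_{11}|\gtrsim H$ on a complex bidisc of fixed radius about $0$, and $\omega$ is supported in a much smaller disc. For each $z$ there are two possibilities. The first is that $|\Psi_1-z_1|\gtrsim H$ on the support of $\omega$; then $|K(z)|\lea H^{-N}$. The second is that $\Psi_1(\zeta_1,\zeta_2)=z_1$ has a holomorphic solution $\zeta_1=\zeta_*(\zeta_2)$ in the bidisc, for $\zeta_2$ in a fixed neighborhood of the projection of the support. In that case stationary phase with parameters \cite[Section 1.1]{So93} gives
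\[
K(z)=H^{-1/2}\int\omega_*(\zeta_2)e^{i\Psi_*(\zeta_2)}\,d\zeta_2,\qquad\Psi_*=\Psi(\zeta_*,\zeta_2)-z_1\zeta_*-z_2\zeta_2.
\]
Each derivative of $\omega_*$ is bounded by finitely many derivatives of $\omega$. We have
\[
|\Psi_*'|=|\Psi_2(\zeta_*,\zeta_2)-z_2|=|\nabla\Psi(\zeta_*,\zeta_2)-z|,\qquad\Psi_*''=\frac{\det\Psi''}{\Psi_{11}}=O(M).
\]
By Cauchy's inequalities, the higher derivatives of $\Psi_*$ are also $O(M)$. Thus $K(z)$ is negligible unless $|\Psi_*'|\le n^\epsilon M$ somewhere, which proves the localization. Moreover, $z_1$ is confined to an interval of length $O(H)$, and for each $z_1$ the variable $z_2$ is confined to an interval of length $O(n^\epsilon M)$. This set has area $O(n^\epsilon D)$, and (a) follows as before.

In (b) the bounds above hold with $\lesssim$ in place of $\lea$, and $H^{-1}\le D^{-1/2}$. If $D\lesssim H$, we are done. Otherwise $|\Psi_*''|\gtrsim M$, and van der Corput's lemma \cite[Chapter VIII]{St93} gives $|K|\lesssim(HM)^{-1/2}$.
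\end{proof}

We apply this lemma in the \emph{plate coordinates} $\zeta$ at a point $x_0$, defined by
\begin{equation}\label{eq:Plate}
(x,y)=(x_0,\psi(x_0))+\ell\zeta_1t(x_0)+\delta\zeta_2e_2,
\end{equation}
with $\Psi(\zeta)=nS(x,y)$. Since $\ell^2[\psi'']\le\delta$, the functions $\bx$ and $\bs=\zeta_2+O(\zeta_1^2)$ have bounded derivatives in $\zeta$. The Hessian $\Psi''$ is congruent, by a bounded shear, to
\[
\begin{pmatrix}n\ell^2a&n\ell\delta b\\ n\ell\delta b&n\delta^2c\end{pmatrix}.
\]
So the upper bounds required in Lemma \ref{lem:Phase} hold with $H$ and $D$ as in \eqref{eq:Parameters}.

For the rest of this section, let $m=\omega e^{inS}$ be as in Lemma \ref{lem:Curved}, with $k_0$ large. Divide $x$ by $X$ and $y$ by $k^2\delta$. In the new coordinates $X=1$, $\ell=1/k$ and $\delta=1/k^2$, and near the strip
\begin{equation}\label{eq:Normalized}
|\psi'|\lesssim1,\qquad|\psi''|\asymp1,\qquad n|a|\lesssim k^2H,\qquad n|b|\lesssim k^2E.
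\end{equation}
Let $s_0\in[1/k,2/k)$ be a power of two. Take a smooth partition of unity in $x$ indexed by the dyadic intervals of length $s_0$, with each function supported within $s_0/4$ of its interval. For a dyadic interval $\tau$ with $s_0\le|\tau|\le1$, let $m_\tau$ be $m$ times the sum of the functions belonging to subintervals of $\tau$. We discard those $\tau$ for which $m_\tau=0$. For the others we fix a point $x_\tau$ in the projection of the support of $m_\tau$, and put
\[
K_\tau(z)=\int m_\tau(\xi)e^{-iz\cdot\xi}\,d\xi,\qquad U_\tau=\{z:|z\cdot t(x_\tau)|\le k^2|\tau|,\ |z_2|\le k^2\},\qquad N(s)=D+Es.
\]

\begin{lemma}\label{lem:Envelopes}
For each $\epsilon>0$, the integral of $|K_\tau|$ outside some union of $O(n^\epsilon N(|\tau|))$ translates of $U_\tau$ is negligible.
\end{lemma}
\begin{proof}
Let $M=D/H\le H$ and $V(x)=n\nabla S(x,\psi(x))$, and define
\[
\|z\|_x=\ell|z\cdot t(x)|+\delta|z_2|.
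\]
These norms are comparable for values of $x$ within $O(\ell)$ of each other.

Consider first an interval of length $s_0$, and use plate coordinates at its marked point $x_0$. Choose $\Lambda$ so that $Q^+$ lies in $\{|\bs|\le\Lambda\}$. By Lemma \ref{lem:Dichotomy}(a), Lemma \ref{lem:Phase}(a) applies. So the kernel has negligible mass outside the set of $z$ with $\|z-n\nabla S(\xi)\|_{x_0}\lesssim n^\epsilon M$ for some $\xi$ in the enlarged plate $Q^+$. We claim that for each such $\xi$,
\begin{equation}\label{eq:NearCurve}
\|n\nabla S(\xi)-V(x)\|_x\lesssim M\quad\text{for some }x=x_0+O(\ell).
\end{equation}
If $H^2<C_0D$, then $M\asymp H$ and we take $x=x_0$. Otherwise $n\ell^2|a|\gtrsim H$. Follow the curve $dx/d\sigma=-b/a$ from $\xi$ to $\sigma=0$. Since $|b/a|\lesssim\ell/\delta$, this moves $x$ by $O(\ell)$. The derivative $w$ of $n\nabla S$ along the curve satisfies $w\cdot t(x)=0$ and $w_2=n(ac-b^2)/a$. Hence $\delta\|w\|_x\lesssim D/H$, which proves \eqref{eq:NearCurve}.

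Now let $|\tau|=s$. By the above, $K_\tau$ is concentrated on the union of the sets $\{\|z-V(x)\|_x\lesssim n^\epsilon M\}$, where $x$ runs over an interval of length $O(s)$. Cut this interval into $O(s/\rho)$ pieces of length $\rho=\min\{s,M/E\}$. By \eqref{eq:Normalized}, $V'\cdot t=na=O(k^2H)$ and $V_2'=nb=O(k^2E)$. So for $x,x_1$ in one piece,
\[
|V_2(x)-V_2(x_1)|\lesssim k^2M,\qquad|(V(x)-V(x_1))\cdot t(x_1)|\lesssim k^2H\rho+k^2E\rho^2\lesssim k^2H\rho.
\]
Since $|t(x)-t(x_1)|\lesssim\rho$, the sets belonging to this piece lie in a translate of
\[
\{z:|z\cdot t(x_1)|\lesssim n^\epsilon(k^2H\rho+kM),\ |z_2|\lesssim n^\epsilon k^2M\}.
\]
Replacing $t(x_\tau)$ by $t(x_1)$ changes $U_\tau$ only up to a bounded dilation. Hence $O\big(n^{2\epsilon}M(1+H\rho/s+M/(ks))\big)$ translates of $U_\tau$ cover this box. We multiply by $s/\rho\le1+Es/M$. Apart from the factor $n^{2\epsilon}$, the total number of translates is
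\[
\lesssim MH+(M+Es)\Big(1+\frac M{ks}\Big)\lesssim MH+Es+\frac{ME}k\lesssim D+Es,
\]
because $ks\ge1$ and $E\le kH$.
\end{proof}

\section{Proofs of Lemmas \ref{lem:Straight}, \ref{lem:Curved} and \ref{lem:Lower}}\label{sec:Key}

\begin{proof}[Proof of Lemma \ref{lem:Straight}]
Split $\omega$ smoothly into $O(\log n)$ pieces supported where $Y/2\le\pm y\le2Y$, with $1/n\le Y\le\delta$, and one piece supported where $|y|\lesssim1/n$.

For a piece of the first kind, use the coordinates $(x/X,y/Y)$. Lemma \ref{lem:Dichotomy}(b) shows that Lemma \ref{lem:Phase}(a) applies, with the values of $H$ and $D$ belonging to $\Sigma(X,Y)$. Since $D$ is nondecreasing in the thickness, the kernel has $L^1$ norm $\lea D^{1/2}$.

For the last piece, use the coordinates $(x/X,ny)$ and absorb $e^{in(S(x,y)-S(x,0))}$ into the amplitude. The remaining phase $nS(X\bx,0)$ has zero Hessian determinant. Its second derivative has modulus $\asymp nX^2[a(x,0)]\le D$ everywhere, so Lemma \ref{lem:Phase}(a) gives the same bound. Interpolation with $p=2$ finishes the proof.
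\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Curved}]
We keep the notation of Lemma \ref{lem:Envelopes}. By duality we take $p\ge2$. If $|\tau|=s_0$, then $\|m_\tau\|_2^2\lesssim k^{-3}\asymp|U_\tau|^{-1}$ and $N(s_0)\asymp D$. Lemma \ref{lem:Envelopes} and the Cauchy--Schwarz inequality give $\|K_\tau\|_1\lea D^{1/2}$. Summing over these $O(k)$ intervals proves the case $p=\infty$.

Let $f\in L^2$ satisfy $|f|\le1$, and let $F_\tau$ be the result of applying the multiplier $m_\tau$ to $f$. It suffices to estimate $F=F_\tau$ for one interval of length $1$, and we consider only subintervals of that interval. For each $s$, we have $\sum_{|\tau|=s}\|F_\tau\|_2^2\lesssim\|f\|_2^2$. The Fourier support of $|F_\tau|^2$ lies in
\[
Z_\tau=\{h:|h_1|\le2|\tau|,\ |h_2-\psi'(x)h_1|\le2k^{-2}\text{ for some }x\in[1/2,2]\text{ within }s_0/4\text{ of }\tau\}.
\]

\smallskip\noindent\emph{Step 1: Averages over envelopes.} Up to a negligible error, the values of $F_\tau$ on a translate $U$ of $U_\tau$ depend only on the values of $f$ on a set of measure $O(n^\epsilon N(|\tau|)|U|)$. Since $m_\tau$ is bounded, $\int_U|F_\tau|^2\lea N(|\tau|)|U|$.

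Fix a large constant $C_1$. The set $Z_\tau\cap\{|h_1|\le C_1/(k^2|\tau|)\}$ lies in a bounded dilate of the box dual to $U_\tau$. Let $\varrho_\tau$ be an $L^1$-normalized Schwartz function adapted to $U_\tau$ whose Fourier transform equals $1$ on this set. Then
\begin{equation}\label{eq:Low}
\big\||F_\tau|^2*\varrho_\tau\big\|_\infty\lea N(|\tau|).
\end{equation}

\smallskip\noindent\emph{Step 2: The $L^4$ estimate.} We show that
\begin{equation}\label{eq:L4}
\sum_{|\tau|=s}\|F_\tau\|_4^4\lea N(s)\|f\|_2^2.
\end{equation}
Use the Whitney decomposition $F_\tau^2=\sum F_{\tau_1}F_{\tau_2}$. Here $\tau_1,\tau_2\subseteq\tau$ have a common length $r$. They are either separated with adjacent parents, or they touch and $r=s_0$. For fixed $r$, the Fourier supports of the products have bounded overlap in the first coordinate. Therefore
\[
\|F_\tau\|_4^4\lea\sum\int|F_{\tau_1}|^2|F_{\tau_2}|^2.
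\]
Since $|\psi''|\asymp1$, every $h\in Z_{\tau_1}\cap Z_{\tau_2}$ has $|h_1|\lesssim1/(k^2r)$. By Plancherel's theorem and \eqref{eq:Low},
\[
\int|F_{\tau_1}|^2|F_{\tau_2}|^2=\int\big(|F_{\tau_1}|^2*\varrho_{\tau_1}\big)|F_{\tau_2}|^2\lea N(r)\|F_{\tau_2}\|_2^2.
\]
Summing over the pairs and over the $O(\log n)$ values $r\le s$ gives \eqref{eq:L4}.

\smallskip\noindent\emph{Step 3: Large values.} Fix $\epsilon>0$ and put $\alpha_s=n^{\epsilon/2}N(s)^{1/2}/s$. We show that
\begin{equation}\label{eq:Level}
\alpha^4\,|\{|F|>\alpha\}|\lea n^{\epsilon}N(s)\|f\|_2^2\qquad\text{for }\alpha\ge\alpha_s.
\end{equation}
Let $B$ be a large power of two. Consider the tree of dyadic intervals of lengths $1,B^{-1},B^{-2},\dots$, ending at length $s$. At any point, and for any interval $\tau_0$ of the tree that has children,
\[
|F_{\tau_0}|\le4\max_{\tau_1}|F_{\tau_1}|\quad\text{or}\quad|F_{\tau_0}|\le B^{3/2}\max_{\tau_1,\tau_2}|F_{\tau_1}F_{\tau_2}|^{1/2}.
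\]
The maxima are over children and over separated pairs of children. Indeed, the first inequality holds if every child separated from the largest one is at most $1/B$ times as large, and otherwise the second holds.

Choose $B$, depending on $\epsilon$, so that $4$ raised to the depth of the tree is $O(n^{\epsilon/4})$. Iterating, we find $\beta\asymp n^{-\epsilon/4}\alpha$ with the following property. Wherever $|F|>\alpha$, either $|F_\tau|>\beta$ for some $\tau$ of length $s$, or $|F_{\tau_1}F_{\tau_2}|>\beta^2$ for two separated children of some $\tau_0$. The first set is controlled by \eqref{eq:L4}. Again by \eqref{eq:L4}, it is enough to prove that $A=\{|F_{\tau_1}F_{\tau_2}|>\beta^2\}$ satisfies
\begin{equation}\label{eq:Broad}
\beta^4|A|\lesssim\sum_{\tau\subset\tau_0,\ |\tau|=s}\|F_\tau\|_4^4.
\end{equation}

Let $r=|\tau_0|$. Summing over the same $\tau$ as in \eqref{eq:Broad}, put
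\[
G=\sum|F_\tau|^2,\qquad G_{\rm lo}=\sum|F_\tau|^2*\varrho_\tau,\qquad G_{\rm hi}=G-G_{\rm lo}.
\]
The terms of $G_{\rm hi}$ have Fourier support in $Z_\tau\cap\{|h_1|\ge1/(k^2s)\}$. There $h_2/h_1=\psi'(x_\tau)+O(s)$, so these sets have bounded overlap. Together with \eqref{eq:Low}, this gives
\begin{equation}\label{eq:HighLow}
\|G_{\rm lo}\|_\infty\lea N(s)/s,\qquad\|G_{\rm hi}\|_2^2\lesssim\sum\|F_\tau\|_4^4.
\end{equation}

Tile the plane by translates of $P=\{|z\cdot t(x_{\tau_0})|\le1/s,\ |z_2|\le1/(rs)\}$. Let $w(z)=|P|^{-1}(1+\|z\|_P)^{-10}$, where $\|\cdot\|_P$ is the norm with unit ball $P$. The function $G*w$ is constant on each tile up to a bounded factor. Since $k^{-2}\le rs$, the Fourier support of $G$ lies in a bounded dilate of the dual box
\[
P^*=\{|h_1|\le s,\ |h_2-\psi'(x_{\tau_0})h_1|\le rs\}.
\]
Hence $G\lesssim G*w$.

Given a tile $P'$, choose a Schwartz function $\vartheta$ adapted to $P'$, with $|\vartheta|\ge1$ on $P'$ and Fourier support in $\frac1{10}P^*$. The Fourier supports $\Sigma_1,\Sigma_2$ of $\vartheta F_{\tau_1}$ and $\vartheta F_{\tau_2}$ lie within $O(rs)$ of two arcs whose slopes differ by $\gtrsim r$. So $|\Sigma_1\cap(\xi-\Sigma_2)|\lesssim rs^2\asymp|P|^{-1}$ for every $\xi$. The functions $\vartheta F_\tau$ with $|\tau|=s$ have boundedly overlapping Fourier supports. By Plancherel's theorem and the Cauchy--Schwarz inequality,
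\begin{equation}\label{eq:Bilinear}
\int_{P'}|F_{\tau_1}F_{\tau_2}|^2\lesssim|P|^{-1}\|\vartheta F_{\tau_1}\|_2^2\|\vartheta F_{\tau_2}\|_2^2\lesssim|P|^{-1}\Big(\int G|\vartheta|^2\Big)^2\lesssim\int_{P'}(G*w)^2.
\end{equation}

On $A$ we have $\beta^2<|F_{\tau_1}F_{\tau_2}|\le G/s$. So on each tile meeting $A$,
\[
G*w\gtrsim s\beta^2\gtrsim n^{\epsilon/2}N(s)/s.
\]
By \eqref{eq:HighLow}, $G*w\le2|G_{\rm hi}|*w$ there. Summing \eqref{eq:Bilinear} over these tiles gives $\beta^4|A|\lesssim\|G_{\rm hi}\|_2^2$. This proves \eqref{eq:Broad}, and hence \eqref{eq:Level}.

\smallskip\noindent\emph{Step 4: Conclusion.} Let $2<p<\infty$. We have $\alpha_s\le\alpha_{s/2}\le2\alpha_s$, and $|F|\le\alpha_{s_0}$ by the case $p=\infty$. For $\alpha\le\alpha_1$ we use the $L^2$ bound, and for $\alpha_s<\alpha\le\alpha_{s/2}$ we use \eqref{eq:Level}. The result is
\[
\sup_{\alpha>0}\alpha^p|\{|F|>\alpha\}|\lesssim n^{O(\epsilon)}\max_{s_0\le s\le1}s^{4-p}N(s)^{p/2-1}\,\|f\|_2^2.
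\]
The $p$th root of the expression being maximized is
\[
s^{1-4\theta}N(s)^\theta\le s^{1-4\theta}D^\theta+s^{1-3\theta}E^\theta.
\]
Each term on the right is monotone in $s$. Evaluating at $s=1$ and $s=s_0$ and using $E\le kD$, we obtain the bound $O(k^{(4\theta-1)_+}D^\theta+E^\theta)$.

Taking $f$ to be an indicator function, we have proved the estimate of the lemma in restricted weak type, for every $2<p<\infty$. The Marcinkiewicz interpolation theorem \cite[Section 1.4]{Gr14}, applied between $p-\epsilon$ and $p+\epsilon$, gives the strong type. This costs only a factor $n^{O(\epsilon)}$, because $k,D,E\le n^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Lower}]
Put $v=v(u)$, $X=\eta_1n^{-u}$ and $\delta=\eta_1n^{-v}$, where $\eta_1$ is a small constant. Each of $k,H,D,E$ is comparable to a power of $n$, so it is either bounded or grows like a positive power. The relations \eqref{eq:Exponents} hold up to constants.

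For a non-zero series $g$, the function $\bar g$ converges as $n\to\infty$ to a non-zero holomorphic function, formed from the terms that minimize $\mu u+\nu v$. We can therefore fix a rectangle $\mathcal G\subset(1/2,2)\times(-1,1)$ in the variables $(\bx,\bs)$ with the following property. On $\mathcal G$, each of $a,b,c,ac-b^2$ has constant sign and modulus comparable to its size. There $e^{-nR}\asymp1$, with bounded derivatives.

Let $T$ be the operator on $\R^2$ with multiplier $(\widehat\phi(\xi_0+\cdot)/\widehat\phi(\xi_0))^n$, and let $\mathcal N=\|\phi^{(n)}\|_{p\to p}$ be its norm. In the first three steps we take $p\ge2$ and use the following test. Suppose that $\widehat f$ is bounded and supported in a set of area $O(A)$ inside a parallelogram $P$, and that $|\int e^{n\Gamma}\widehat f\,|\gtrsim A$. Then $|Tf|\gtrsim A$ on a small multiple of the box dual to $P$. Since $\|f\|_p\le\|f\|_\infty^{2\theta}\|f\|_2^{2/p}$, we get
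\begin{equation}\label{eq:Test}
\mathcal N\gtrsim\big(A/\|f\|_\infty\big)^{2\theta}\big(A/|P|\big)^{1/p}.
\end{equation}

\smallskip\noindent\emph{Step 1: Dispersion.} We show that $\mathcal N\gtrsim D^\theta$, and we may assume $H\to\infty$. Let $\omega\ge0$ be a fixed bump function in the plate coordinates \eqref{eq:Plate}, supported in a small square well inside $\mathcal G$. Take $\widehat f=\omega e^{-inS}$. Lemma \ref{lem:Phase}(b) gives
\begin{equation}\label{eq:Sup}
\|f\|_\infty\lesssim\ell\delta D^{-1/2}.
\end{equation}
Now apply \eqref{eq:Test} with $A\asymp|P|\asymp\ell\delta$.

In the next two steps we show that $\mathcal N\gtrsim k^{4\theta-1}D^\theta$, and we may assume $k\to\infty$. The whole strip has area $\asymp A=X\delta$ and lies in a rectangle of area $O(k^2A)$. Since $2\theta-2/p=4\theta-1$, it suffices to find a test function on the whole strip that still satisfies \eqref{eq:Sup}.

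\smallskip\noindent\emph{Step 2: Focusing when $H\to\infty$.} Take $\widehat f=\omega e^{-inS}$, where $\omega(\bx,\bs)\ge0$ is a fixed bump function supported in a square of small side $\eta$ at the center of $\mathcal G$. Put $\rho=x/\ell$, and split $\omega$ smoothly into $O(k)$ pieces of length $\eta$ in $\rho$. Each piece satisfies \eqref{eq:Sup}. We show that only boundedly many pieces matter at a given $z$.

Regard $h=nS-z\cdot\xi$ as a function of $(\rho,\bs)$. Then
\[
h_{\bs\bs}=n\delta^2c,\qquad h_{\rho\bs}=n\ell\delta b,\qquad h_{\rho\rho}=n\ell^2a+(\ell^2\psi''/\delta)\,h_{\bs}.
\]
A piece on whose support $|\nabla h|\ge\eta H$ contributes negligibly, by integration by parts in plate coordinates. Suppose that $|\nabla h|\le\eta H$ at two points $(\rho_1,\bs_1)$ and $(\rho_2,\bs_2)$ of the square, with $L=\rho_2-\rho_1\ge1$. In what follows the constants do not depend on $\eta$.

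Since $|\bs_1-\bs_2|\le\eta$, we also have $|\nabla h|\lesssim\eta H$ at $(\rho_2,\bs_1)$. On the segment from $(\rho_1,\bs_1)$ to $(\rho_2,\bs_1)$ the function $h_{\bs}$ is monotone, because $b$ has constant sign. Hence $|h_{\bs}|\lesssim\eta H$ on the segment, and $n\ell\delta[b]\lesssim\eta H$. Integrating $h_{\rho\rho}$ along the segment gives $Ln\ell^2[a]\lesssim\eta H(1+L)$, so $n\ell^2[a]\lesssim\eta H$. Finally, the first identity in \eqref{eq:Codazzi} gives
\[
n\delta^2[c]\le n\ell^2[a]+n\ell\delta[b]/k\lesssim\eta H.
\]
Thus $H\lesssim\eta H$, which is false for small $\eta$. So $f$ satisfies \eqref{eq:Sup}.

\smallskip\noindent\emph{Step 3: Focusing when $H$ is bounded.} Now $D\asymp1$. Put $\Phi(x,\sigma)=nS(x,\psi(x)+\sigma)$, so that $na=\Phi_{xx}-\psi''\Phi_\sigma$. Let $\lambda(x)=\Phi_{xx}(x,0)/\psi''(x)$, and take
\[
\widehat f=\omega_1(\bx)\,\omega_2'(\bs)\,e^{-i\Phi(x,0)-i\lambda(x)\sigma},
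\]
with bump functions $\omega_1,\omega_2$ to be chosen. Then $e^{n\Gamma}\widehat f=\omega_1\omega_2'\,e^{-nR+i\Theta}$, where
\[
\Theta|_{\bs=0}=0,\qquad\Theta_{\bs}|_{\bs=0}=-n\delta a(x,0)/\psi'',\qquad\Theta_{\bs\bs}=n\delta^2c.
\]
Since $H$ is bounded, $e^{-nR+i\Theta}$ converges uniformly in $(\bx,\bs)$ to an analytic function $G$.

Because $k\to\infty$, we have $v>u$. By the minimality of $v$, the series $R$ has a term with $\nu\ge1$ and $\mu u+\nu v=1$. So the limit of $nR$ depends on $\bs$, and $G_{\bs}\not\equiv0$. We can therefore choose $\omega_1,\omega_2$ with $\iint G\,\omega_1\omega_2'\ne0$. This gives $|\int e^{n\Gamma}\widehat f\,|\gtrsim X\delta$.

Let $W(r)=\int\omega_2'(\bs)e^{ir\bs}\,d\bs$, a Schwartz function with $W(0)=0$. Up to a constant factor,
\[
f(z)=\delta\int\omega_1(x/X)\,W(r(x))\,e^{i(z_1x+z_2\psi(x)-\Phi(x,0))}\,dx,\qquad r(x)=\delta(z_2-\lambda(x)).
\]
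The second derivative of the phase is $\psi''r/\delta$, which has modulus $\asymp|r|/\ell^2$. The function $\lambda/n$ is a fixed Puiseux series, so $r$ is monotone if $\eta_1$ is small. For $j\in\Z$, the set $\{2^j\le|r|<2^{j+1}\}$ thus consists of at most two intervals. On them the amplitude and its total variation are $O(\min\{2^j,1\})$. Van der Corput's lemma gives
\[
|f(z)|\lesssim\ell\delta\sum_j2^{-j/2}\min\{2^j,1\}\lesssim\ell\delta,
\]
which is \eqref{eq:Sup}.

\smallskip\noindent\emph{Step 4: Separation.} We show that $\mathcal N\gtrsim E^\theta$, now taking $p\le2$. By Step 1 we may assume $E/D\to\infty$, so that $k\to\infty$. Use the linear coordinates $(x,y)=(X\zeta_1/k^2,\delta\zeta_2)$. Since $X|\psi'|\lesssim k^2\delta$, the Hessian of $nS$ in $\zeta$ is congruent, by a bounded shear, to the symmetric matrix with entries $n\ell^2a/k^2$, $n\ell\delta b/k$ and $n\delta^2c$. Let $L\le H$ be the maximum of $1$ and the sizes of these entries.

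Choose points $\zeta^1,\dots,\zeta^J$ on the curve $\bs=\text{constant}$ through the center of $\mathcal G$, well inside $\mathcal G$. Put $z^j=-n\nabla_\zeta S(\zeta^j)$. Along this curve, the second coordinate of $n\nabla_\zeta S$ has $\bx$-derivative $nX\delta b$, of modulus $\asymp E$. So, for any fixed $C_2$, we can choose $J\asymp E/L$ points for which the discs $B_j=\{|z-z^j|\le C_2L\}$ are disjoint.

Let $\widehat f_j(\zeta)=\omega(\zeta-\zeta^j)$, where $\omega$ is a fixed bump function of small support. By Plancherel's theorem,
\[
\|Tf_j\|_2\asymp1,\qquad\big\||z-z^j|\,Tf_j\big\|_2\lesssim L.
\]
Hence $\int_{B_j}|Tf_j|^2\gtrsim1$ if $C_2$ is large. Also $\|Tf_j\|_\infty\lesssim L^{-1/2}$. This is trivial if $L$ is bounded. Otherwise the phase has second derivative of modulus $\asymp L$ in a fixed direction on the support of $\widehat f_j$, and van der Corput's lemma applies. It follows that
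\[
\int_{B_j}|Tf_j|^p\gtrsim L^{1-p/2}=L^{p\theta}.
\]
All the $f_j$ have the same modulus. The Marcinkiewicz--Zygmund inequality \cite[Section 5.5]{Gr14} now gives
\[
J^{1/p}L^\theta\lesssim\Big\|\Big(\sum_j|Tf_j|^2\Big)^{1/2}\Big\|_p\le\mathcal N\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p\lesssim\mathcal NJ^{1/2}.
\]
Thus $\mathcal N\gtrsim(JL)^\theta\asymp E^\theta$.
\end{proof}

\section{Examples}\label{sec:Examples}

For the Lax--Wendroff scheme only dispersion contributes. We now give finitely supported examples of the other two mechanisms. By Theorem \ref{thm:Main}, it is enough to inspect rays and root branches.

\subsection{A real symmetric function with corners at $p=4/3$ and $p=4$}\label{ssec:BR}

Let $\widehat\phi=1-\frac1{16}(\cos\xi_1+\cos\xi_2-1)^2$. Then $\Omega(\phi)$ is the smooth closed curve $\cos\xi_1+\cos\xi_2=1$. Since $S=0$, we have $\mathsf d=\mathsf e=0$.

Rays and branches transversal to the curve have $\mathsf k=0$. A root branch tangent to the curve follows it, and has $R\asymp\sigma^2$ and $v(u)=\max\{u,1/2\}$. So $\mathsf k\le1/4$, with equality at $u=0$ at any point of non-zero curvature. Therefore
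\[
\gamma(p)=(\theta-1/4)_+.
\]
This realizes the middle case of Corollary \ref{cor:Shape}(c).

Although $\gamma$ vanishes on $[4/3,4]$, the scheme is not stable for any $p\ne2$. If it were, parabolic rescaling at a point of non-zero curvature would make $e^{-(y-x^2)^2}$ an $L^p$ multiplier. This is excluded by a theorem of Kenig and Tomas \cite{KT80}.

\subsection{A single maximum with corners at $p=6/5$ and $p=6$}

There is a finitely supported $\phi\in\mathcal H_2^*$ with $\Omega(\phi)=\{0\}$ and
\[
R=(y-x^2)^2+x^8+O(|\xi|^{20}),\qquad S=x^3y-\tfrac9{10}x^5+O(|\xi|^{20}).
\]
To construct it, take a trigonometric polynomial with the required Taylor expansion at $0$. Its modulus is less than $1$ in a punctured neighborhood of $0$. Multiply it by a high power of $1-w^{10}$, where $w=(2-\cos x-\cos y)/4$.

On rays, and on branches not tangent to the $x$-axis, we have $u\ge1/4$ and $\mathsf k=0$. Since $S=O(|\xi|^4)$, these contribute nothing. The remaining root branches are the two halves of a curve $y=x^2+O(x^{16})$. On them, up to sign,
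\[
R\asymp\sigma^2+x^8,\qquad a=6x\sigma+O(|\xi|^{17}),\qquad b=3x^2+O(|\xi|^{17}),\qquad c=O(|\xi|^{17}).
\]
So $u\ge1/8$ is admissible and $v(u)=\max\{u,1/2\}$. From \eqref{eq:Parameters} we find
\[
\mathsf d(u)=0,\qquad\mathsf k(u)=(1/4-u)_+,\qquad\mathsf e(u)=(1/2-3u)_+.
\]
Taking $u=1/8$ gives
\[
\gamma(p)=\tfrac18\max\{\theta,\ 4\theta-1\}.
\]
No individual wave packet disperses here, yet the norm grows like a power of $n$ for every $p\ne2$. Separation of packets determines the rate for $6/5<p<6$, and focusing determines it outside that range.

\end{document}
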